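\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\p}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{A Lefschetz theorem for a single rational curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

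A general curve section of a smooth complex quasi-projective variety carries its whole fundamental group. Koll\'ar proved that on a rationally connected variety, rational curves can take over this role \cite{kol00,kol03}. His result holds in every characteristic, for separably rationally connected (SRC) varieties and the algebraic fundamental group $\pi_1$.

\begin{thm}[{\cite[Theorem 3, Corollary 5]{kol03}}]\label{kollar}
Let $X$ be a smooth projective SRC variety over a field $k$, and let $x\in X(k)$. There is a geometrically irreducible family $F:W\times\p^1\to X$ of very free curves, with $F(W\times 0)=x$, such that for every open $X^0\subset X_{\bar k}$ containing $x$ the map $\pi_1(F^{-1}X^0)\to\pi_1(X^0)$ is onto. For every finite quotient $G$ of $\pi_1(X^0)$, the map $\pi_1(F_w^{-1}X^0)\to G$ is onto for general $w$.
\end{thm}

Criteria for a given family to have this property were found in \cite{kol15}. In these results the curve is chosen after $X^0$, and in positive characteristic also after $G$. We show that it can be chosen first. If $\dim X=n$, one rational curve of degree $O(d^{n-1})$ works for the complements of all divisors of degree $\le d$ that avoid $x$. We also show that, with curves of degree $O(r)$, the conclusion of (\ref{kollar}) holds for \emph{every} subfamily of codimension $\le r$. Both orders of growth are optimal.

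In positive characteristic no curve surjects onto $\pi_1(\A^2)$, so the ramification has to be bounded. We do this without bounding the degree of the covers.

\begin{defn}\label{def}
Let $X$ be a normal variety over an algebraically closed field $K$. A \emph{cover} is a finite, surjective, separable morphism $\pi:Y\to X$ with $Y$ normal and irreducible. It is \emph{nontrivial} if $\deg\pi>1$. Differential operators on $X$ extend uniquely to $K(Y)$.

Let $D$ be an effective Cartier divisor. The cover is \emph{bounded by $D$} if it is \'etale over $X\setminus D$ and, on the smooth locus of $X$, every local differential operator of order $\le j$ maps $\pi_*\cO_Y$ into $(\pi_*\cO_Y)(jD)$, for all $j$.

By (\ref{props}), these covers correspond to the open subgroups of a quotient $\pi_1(X,D)$ of $\pi_1(X\setminus D)$. In characteristic zero, $\pi_1(X,D)=\pi_1(X\setminus D)$. In general it surjects onto the tame fundamental group, and $\pi_1(X\setminus D)=\varprojlim_m\pi_1(X,mD)$.

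A smooth curve mapping to $X$, but not into $D$, surjects onto $\pi_1(X,D)$ iff it lifts to no nontrivial cover bounded by $D$. Base points play no role in such statements, and we omit them.
\end{defn}

\begin{rem}[Earlier work]
The definition is modeled on the ramification theory of \cite{as}. For curve sections, the tame Lefschetz theorem is in \cite{dri,ek}. Deligne asked whether one curve section preserves the monodromy of all $\ell$-adic local systems of bounded rank and ramification; see \cite{es}. Rank one was settled in \cite{ks,es}. For finite coefficients and bounded rank, Hu and Teyssier \cite{ht} find finitely many hyperplane sections, one of which works for each local system. For hyperplanes, the size of the exceptional set in Bertini's irreducibility theorem is studied in \cite{ps}.
\end{rem}

\section{Statements of the main results}

In (\ref{single})--(\ref{sharp}), $X\subset\p^M$ is a smooth projective SRC variety of dimension $n\ge2$ over a field $k$, and $x\in X(k)$. Degrees are measured by the hyperplane class $H$.

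The field $k$ is \emph{large} if the $k$-points are dense on every irreducible $k$-variety with a smooth $k$-point. Algebraically closed fields, local fields and all fields $k((u))$ are large.

\begin{thm}\label{single}
Assume that $k$ is large. There is a constant $c$ such that for every $d\ge1$ there is a very free $k$-morphism
$$
f:\p^1\to X,\qquad f(0)=x,\qquad \deg f\le c\,d^{\,n-1},
$$
with the following property. For every algebraically closed field $K\supset k$ and every effective divisor $D\subset X_K$ of degree $\le d$ with $x\notin D$,
$$
\pi_1(\p^1_K\setminus f^{-1}D)\to\pi_1(X_K,D)\quad\mbox{is surjective.}
$$
\end{thm}

Over an arbitrary field we get a geometrically irreducible family of such curves; see (\ref{anyfield}). The second theorem also holds over any field. Its case $r=0$ contains (\ref{kollar}).

\begin{thm}\label{codim}
There is a constant $c$ such that for every $r\ge0$ there is a family $F:W\times\p^1\to X$ of curves of degree $\le c(r+1)$, defined over $k$, with the following properties.
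\begin{enumerate}
\item $W$ is smooth, geometrically irreducible and open in $\Hom(\p^1,X,0\mapsto x)$. It has a compactification with a smooth $k$-point.
\item Every $F_w$ is a very free immersion. Given a prime divisor of $X_{\bar k}$, a general $F_w$ meets it at some point of $\p^1\setminus 0$.
\item Let $K\supset k$ be algebraically closed and $\emptyset\ne X^0\subset X_K$ open. For every irreducible subvariety $Z\subset W_K$ of codimension $\le r$, the map $Z\times\p^1\to X_K$ is dominant and
$$
\pi_1\bigl((Z\times\p^1)\cap F^{-1}X^0\bigr)\to\pi_1(X^0)\quad\mbox{is surjective.}
$$
\item For every finite quotient $G$ of $\pi_1(X^0)$, the map $\pi_1(F_w^{-1}X^0)\to G$ is surjective for all $w$ outside a closed subset of $W_K$ of codimension $>r$.
\end{enumerate}
\end{thm}

\begin{cor}\label{families}
With $W$ as in (\ref{codim}), let $S$ be a $K$-variety of dimension $\le r$. Let $\cY^0$ be finite and \'etale over an open subset of $X_K\times S$, with irreducible fibers $Y^0_s$ for $s\in S(K)$. Then for general $w\in W(K)$, the curve $\p^1_w\times_XY^0_s$ is irreducible for all $s\in S(K)$ at once.
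\end{cor}

\begin{rem}\label{sharp}
These statements are sharp in the following ways, as we prove in Section 4.
\begin{enumerate}
\item For every $X$, the degree in (\ref{single}) must be at least $c'd^{n-1}$, and the degree in (\ref{codim}) at least $c'r$, for some $c'>0$.
\item Our curve $f$ has a cusp at $x$. In characteristic $p$, no immersion $\p^1\to X$ satisfies (\ref{single}) once $d\ge(4p^2+1)\deg X$.
\item In characteristic $p$, the hypothesis $x\notin D$ cannot be dropped. A rational curve that works for all $D$ of degree $\le d$ not containing it has degree at least $c'd^{n}$.
\end{enumerate}
In characteristic zero we do not know whether the cusp, or the hypothesis $x\notin D$, can be removed while keeping the exponent $n-1$.
\end{rem}

The obstruction (\ref{sharp}.2) disappears for curves of high genus. For them our lemmas quickly give the following.

\begin{thm}\label{ci}
Let $X$ be a normal projective variety of dimension $\ge2$ over an algebraically closed field, and $D$ an effective Cartier divisor. There is a smooth complete intersection curve $C\subset X$ such that $\pi_1(C\setminus D)\to\pi_1(X,D)$ is surjective.
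\end{thm}

By (\ref{props}.4), an $\ell$-adic local system on $X\setminus D$ whose conductors along curves are bounded by $D$ is a representation of $\pi_1(X,4D)$. So (\ref{ci}) answers Deligne's question, and no bound on the rank is needed.

\section{Lifting curves to covers}

In this section $K$ is algebraically closed and $X\subset\p^M_K$ is a normal projective variety of dimension $n$. We write $H$ also for its pull back to a cover.

\begin{lem}\label{lift}
Let $\pi:Y\to S$ be a cover and $T\to S$ a morphism, with $T$ normal and irreducible.
\begin{enumerate}
\item A lifting to $Y$ at the generic point of $T$ extends to $T$.
\item If $T\to S$ is smooth, every lifting lands in the \'etale locus of $\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
The closure of the generic section in $T\times_SY$ is finite and birational over $T$, which gives (1). In (2), $T\times_SY$ is normal, so the section is one of its connected components. \'Etaleness descends along the flat map $T\to S$.
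\end{proof}

A family of nodal curves over a discrete valuation ring with smooth generic fiber is normal. So liftability passes to nodal degenerations. In a family of maps $\p^1\to X$ the liftable ones form a constructible set, which is therefore closed.

The next lemma is Newton's method, in the form usually attributed to Tougeron.

\begin{lem}\label{newton}
Let $\Phi:S\to S'$ be a morphism of smooth varieties with \'etale coordinates, $A$ a $K$-algebra and $\gamma\in S(A)$. Assume that $\theta\in A$ kills the cokernel of the Jacobian matrix of $\Phi$ at $\gamma$. Let $\epsilon$ be a vector of $\dim S'$ variables. Then the $A[[\epsilon]]$-point of $S'$ with coordinates $\Phi(\gamma)+\theta^2\epsilon$ lifts to an $A[[\epsilon]]$-point of $S$ extending $\gamma$.
\end{lem}

\begin{proof}
Let $J$ be the Jacobian matrix and choose $J'$ with $JJ'=\theta I$. Taylor expansion gives $\Phi(\gamma+\theta J'v)=\Phi(\gamma)+\theta^2(v+Q(v))$, where $Q$ has coefficients in $A$ and order $\ge2$. Now solve $v+Q(v)=\epsilon$.
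\end{proof}

\begin{say}[Taylor expansions]\label{taylor}
Let $\operatorname{Spec}A\subset X$ be an open set with \'etale coordinates, on which $D=(b=0)$. Let $B$ be the normalization of $A$ in $K(Y)$, and let $\partial^{[\beta]}$ denote the divided power derivatives. Then
$$
\tau_b(z)=\sum_\beta b^{|\beta|}\,\partial^{[\beta]}z\;\epsilon^\beta
$$
defines a ring homomorphism $K(Y)\to K(Y)[[\epsilon]]$. The condition in (\ref{def}) says that $\tau_b(B)\subset B[[\epsilon]]$.

This can be checked in codimension one on $Y$. It can also be checked on any $A$-subalgebra of $B$ with fraction field $K(Y)$. Indeed, $\tau_b(B)$ then lies in the fraction field of the normal ring $B[[\epsilon]]$ and is integral over that ring.
\end{say}

\begin{lem}\label{props}
Consider covers $\pi:Y\to X$ that are \'etale over $X\setminus D$, and let $R_\pi$ denote the ramification divisor (the different).
\begin{enumerate}
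\item Subcovers and composita of covers bounded by $D$ are bounded by $D$.
\item If $\pi$ is tame over the generic points of $D$, it is bounded by $D$.
\item If $\pi$ is bounded by $D$, then $R_\pi\le n\pi^*D$. If $R_\pi\le\pi^*D$, then $\pi$ is bounded by $2D$.
\item Let $\pi$ be Galois. Assume that for every smooth curve $g:C\to X$ not mapping into $D$, the upper ramification breaks of the pull back at each $s\in C$ are $\le\mult_sg^*D$. Then $\pi$ is bounded by $4D$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (\ref{taylor}). For the rest we work at a point of codimension one, where $X$ and $Y$ are smooth.

In (2), the cover is \'etale locally $v^e=u$, with $u\mid b$ and $e$ invertible. Here $\tau_b(u)/u$ is an integral power series with constant term 1, so it has an integral $e$th root.

If $\pi$ is bounded by $D$, then $b$ kills the cokernel of $T_Y\to\pi^*T_X$, so the determinant divides $b^n$. Conversely, if the determinant divides $b$, then $b$ kills the cokernel. Then (\ref{newton}), applied to the tautological point of $Y$, shows that $\tau_{b^2}$ is integral. This proves (3).

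For (4), consider a component of $D$ of multiplicity $m$. Choose coordinates at a general point of it such that each of the $n$ families of coordinate curves is transversal to it. Let $C'$ be the normalized preimage of a general curve $C$ of the $i$th family. The different of $C'/C$ has valuation $\int_{-1}^\infty(1-1/|G^v|)\,dv\le m+1\le2m$, measured on $C$, where $G^v$ are the upper ramification groups. Thus $b^2\partial_i$ preserves $\cO_{C'}$. For $z\in B$, a pole of $b^2\partial_iz$ along a divisor of $Y$ would give a pole on $C'$. So $b^2$ kills the cokernel of $T_Y\to\pi^*T_X$, and (\ref{newton}) applies again.
\end{proof}

The next lemma makes a bound on $\deg\pi$ unnecessary. The use of the Frobenius trace in its proof is standard; compare \cite{kee}.

\begin{lem}\label{sections}
There is a constant $c_0\ge0$, depending only on $X\subset\p^M$, with the following property. If $Y$ is a nontrivial cover bounded by some $D\in|dH|$, and $l=nd+c_0$, then $H^0(Y,lH)\ne H^0(X,lH)$.
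\end{lem}

\begin{proof}
In characteristic zero, let $\mathcal F$ be the push forward to $X$ of the canonical sheaf of a resolution of $Y$. In characteristic $p$, let $\mathcal F=\pi_*\mathrm{Fr}^e_*\omega_Y$ with $e\gg0$. By Grauert--Riemenschneider vanishing, respectively Serre vanishing, $H^i(X,\mathcal F(jH))=0$ for $i,j>0$. So $\mathcal F((n+1)H)$ is $0$-regular, hence globally generated.

The trace $\mathcal F\to\pi_*\omega_Y$ is generically onto. Fix an inclusion $\omega_X\subset\cO_X(c'H)$ with $c'\ge 0$. By (\ref{props}.3), $\omega_Y\subset\cO_Y((nd+c')H)$. With $c_0=c'+n+1$, the sheaf $\pi_*\cO_Y(lH)$ is therefore generically generated by global sections. Its rank is $>1$.
\end{proof}

\begin{lem}\label{leading}
Let $Y$ be bounded by $D$. Let $f$ be a map from a smooth projective curve $C$ to the smooth locus of $X$, with $f(C)\not\subset D$, and let $f':C\to Y$ be a lifting. For $0\ne z\in H^0(Y,lH)$, let $\nu$ be the least $|\beta|$ with $(\partial^{[\beta]}z)\circ f'\ne0$. Then the functions $(\partial^{[\beta]}z)\circ f'$ with $|\beta|=\nu$ are the local components of a nonzero global section of
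$$
\Sym^\nu f^*\Omega_X\otimes f^*\cO_X(lH+\nu D).
$$
If $f$ is an embedding, $f^*\Omega_X$ can be replaced by the conormal bundle.
\end{lem}

\begin{proof}
For general $s\in C$, the cover is \'etale at $f'(s)$ and $z$ has multiplicity $\nu$ there. The functions in question are the coefficients of its leading form. So they define a rational section, independent of the coordinates and of the trivialization of $H$. By (\ref{def}) its poles are bounded by $\nu f^*D$. If $f$ is an embedding, then near such a point $z$ lies in the $\nu$th power of the ideal of $f'(C)$.
\end{proof}

\begin{say}[Proof of (\ref{ci})]
Enlarge $D$ so that $D\in|dH|$, and set $l=nd+c_0$. Cut $X$ successively by general hypersurfaces of degrees $>l+d$. The intermediate intersections are normal. By the Enriques--Severi--Zariski lemma, we can take the degrees so large that $H^0(X,lH)\to H^0(C,lH)$ is onto for the resulting smooth curve $C$.

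Suppose that $C$ lifts to a nontrivial cover $Y$ bounded by $D$. By (\ref{sections}), some nonzero $z\in H^0(Y,lH)$ vanishes on the lifting, so $\nu\ge1$ in (\ref{leading}). The bundle there is then a sum of line bundles $\cO_C(jH)$ with $j<l+\nu d-\nu(l+d)\le0$. It has no nonzero section, a contradiction.\qed
\end{say}

\section{Proofs of the theorems}

We first reduce (\ref{codim}) to a statement about curves with a prescribed jet, and prove that statement by degenerating to a comb. Then we use the case $r=0$ to prove (\ref{single}). For the deformation theory of rational curves and stable maps we refer to \cite{kol96,ak}.

Call $f:\p^1\to X$ \emph{$\ell$-free} if all summands of $f^*T_X$ have degree $\ge\ell$. Let $f$ be $\ell$-free and let $\xi$ be an effective divisor of degree $\ell$ on $\p^1$. The scheme of $\ell$-free maps $g$ with $g|_\xi=f|_\xi$ is smooth. Let $M(f,\xi)$ be its connected component through $f$. The evaluation map $M(f,\xi)\times\p^1\to X$ is smooth away from $\xi$. We call $(f,\xi)$ \emph{bad} if this map lifts to a nontrivial cover. Equivalently, its generic fiber is not geometrically irreducible.

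\begin{prop}\label{jets}
There is a constant $c$ such that for every $\ell\ge3$ there is a family $W$ of $\ell$-free curves of degree $\le c\ell$, satisfying (\ref{codim}.1--2), such that no pair $(f,\xi)$ with $f$ a geometric point of $W$ is bad.
\end{prop}

\begin{say}[Proof of (\ref{jets}) $\Rightarrow$ (\ref{codim}) and (\ref{families})]
Take $\ell=2(r+n)+1$. Let $Z\subset W_K$ be irreducible of codimension $\le r$, and let $f\in Z$ be a smooth point. Then $T_fZ$ has codimension $\le r+n$ in $H^0(f^*T_X)$.

Let $\mathcal Q$ be the quotient of $f^*T_X$ by the subsheaf that $T_fZ$ generates. That subsheaf has no $H^1$, so $h^0(\mathcal Q)\le r+n$. Every line bundle quotient of $f^*T_X$ has degree $\ge\ell$. Hence $\mathcal Q$ is torsion, and it is killed by an effective divisor $\zeta$ of degree $\le r+n$. In particular $Z\times\p^1\to X$ is dominant.

We claim that the general member of $Z$ does not lift to a given nontrivial cover $Y$. Suppose that it does. Since $Y\to X$ is generically \'etale, a lifting of the geometric generic member is defined over a finite separable extension of $K(Z)$. Thus $Z'\times\p^1\to X$ lifts to $Y$, for some $Z'$ \'etale over the smooth locus of $Z$. Choose $f$ in the image of $Z'$, with its lifting $f'$. Pick $s_0\in\p^1$ with $f(s_0)$ outside the branch locus, and pick $\xi\ge2\zeta+s_0$ of degree $\ell$.

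Let $g$ be a deformation of $f$ in $M(f,\xi)$ over an Artin local ring $(R,\m_R)$. Locally on $\p^1$, the coordinates of $g$ and $f$ agree modulo $\theta^2\m_R$, where $\theta$ is an equation of $\zeta$. By (\ref{newton}), $g$ lifts locally to $Z'\times\p^1$, hence to $Y$, extending $f'$. These local liftings to $Y$ agree away from the branch locus, so they glue.

Let $M'\to M(f,\xi)$ be the scheme of liftings that send $s_0$ to $f'(s_0)$. Such liftings are unique, so this is a monomorphism. We have just seen that it has sections over all Artinian neighborhoods of $f$. It is therefore an open immersion near $f'$. By (\ref{lift}.1), $(f,\xi)$ is bad. This contradiction proves the claim.

Thus the $w$ for which $F_w$ misses $X^0$, or lifts to the cover attached to a proper subgroup of $G$, form a closed set of codimension $>r$. This is (\ref{codim}.4). It implies (\ref{codim}.3), since for each $G$ some member of $Z$ surjects onto $G$.

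In (\ref{families}), the pairs $(w,s)$ for which the conclusion fails form a constructible set. Its fibers over $S$ have codimension $>r$ in $W$, so it does not dominate $W$.\qed
\end{say}

The following lemma is the only place where (\ref{kollar}) is used.

\begin{lem}\label{V}
Over $\bar k$, the scheme of very free maps $\p^1\to X$ has an irreducible component $V$ that contains a map with $0\mapsto x$, and whose general member does not lift to any given nontrivial cover.
\end{lem}

\begin{proof}
Apply (\ref{kollar}) over the field $\bar k(X)$, with the generic point as base point. The resulting family lies in one component $V_1$. Every cover is \'etale over the generic point, so for each nontrivial cover some member of $V_1$ does not lift. Since liftability is closed, the general member does not lift.

Take a general $v\in V_1$ and a very free curve $u$ joining $x$ to a point of $v$ \cite[IV.3.9]{kol96}. The nodal curve $u\cup v$ is unobstructed. Its nearby smoothings lie in one component $V$, and some of them pass through $x$. Its deformations that keep the node dominate $V_1$. If the general member of $V$ lifted to a cover, so would the general member of $V_1$.
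\end{proof}

\begin{say}[Dilatations]\label{dil}
We use a construction familiar from N\'eron models. Let $\cC\to\Delta$ be a family of projective nodal curves of genus 0 over a smooth curve, with smooth generic fiber. Let $f:\cC\to X$ be a morphism. Let $\Xi\subset\cC$ be an effective Cartier divisor with local equation $\theta$; it may contain components of fibers.

Blow up $X\times\cC$ along the graph of $f|_\Xi$, and let $\cX$ be the open set where $\theta$ generates the exceptional ideal. In \'etale coordinates $y$ centered on the graph of $f$, this is the substitution $y=\theta y'$. So $\cX\to\cC$ is smooth, and it equals $X\times\cC$ away from $\Xi$. Over a curve with no component in $\Xi$, its sections are the maps to $X$ that agree with $f$ on $\Xi$.

A section over a fiber $C$, inducing $g:C\to X$, has normal bundle $\cN=g^*T_X\otimes\cO(-\Xi)|_C$. The scheme of sections is smooth over $\Delta$ at this point if $H^1(C,\cN)=0$. This holds if $\cN$ is nef on every component of $C$, and then $\cN$ is also globally generated.
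\end{say}

\begin{say}[Proof of (\ref{jets})]
\emph{Step 1: the family.} We use a Galois invariant comb, as in \cite{kol99,kol03}.

Choose $g\in V$ with $g(0)=x$. It has positive intersection number with all but finitely many prime divisors, and the exceptions avoid $x$. Choose very free curves $g_1,\dots,g_m$ with $g_i(0)=x$ that meet the exceptions. After a small deformation, all these curves are unramified at $0$ and defined over a finite separable extension $k'/k$.

Form a comb over $k$ whose handle $\p^1$ is contracted to $x$. Its teeth are attached at points of $\A^1\setminus0$ and are conjugates of $g,g_1,\dots,g_m$. We require that each of these curves occur at least $2\ell+1$ times, and that there be $O(\ell)$ teeth in all. If $k$ is infinite, attach them at closed points with residue field $k'$. If $k$ is finite, use closed points whose residue fields have degrees $2\ell+1,\dots,2\ell+1+m$ over $k'$.

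View the comb as a stable map to $\p^1\times X$, of degree 1 over $\p^1$, with a marked point going to $(0,x)$. It is unobstructed and has no automorphisms. So it is a smooth $k$-point of the projective moduli space of such maps, and there is a universal family near it. The component $\bar W$ through this point is geometrically irreducible.

Consider any comb with contracted handle and at least $\ell$ teeth, all very free. Twist the pull back of $T_X$ down by one point on the handle and one point on each of $\ell$ teeth. The result has no $H^1$, so nearby smoothings are $\ell$-free. With \cite[II.3.14]{kol96}, this shows that the $\ell$-free immersions form a dense open subset $W'\subset\bar W$.

Each tooth moves through $x$, so it has intersection number $\ge\mult_xD'$ with any prime divisor $D'$. By our choice of teeth, the comb has intersection number $>\mult_xD'$. A general member of $W'$ has a general tangent direction at $x$, so it meets $D'$ elsewhere too. Thus (\ref{codim}.1--2) hold for every dense open subset of $W'$.

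The bad pairs form a constructible subset of $W'\times|\cO_{\p^1}(\ell)|$, by \cite[9.7.7, 15.6.5]{ega}. It remains to show that this subset does not dominate $W'$. Suppose that it does. We may assume that $k=\bar k$.

\smallskip
\emph{Step 2: a degeneration.} Keep $\ell+1$ teeth equal to $g$, and smooth all the other nodes. This gives a point of $\bar W$, still in the locus with a universal family, of the form
$$
C=C_0\cup C_1\cup\dots\cup C_{\ell+1}.
$$
Its handle $C_0$ is $\ell$-free and its teeth belong to $V$.

Since $|\cO_{\p^1}(\ell)|$ is proper, the closure of the bad set contains a point over $[C]$. So there are a smooth affine pointed curve $(\Delta,0)$, a family $f:\cC\to X$ with special fiber $C$, and a relative divisor $\xi\subset\p^1\times\Delta$, such that $(f_\eta,\xi_\eta)$ is bad at the geometric generic point.

After a finite base change, the evaluation map of $M(f_\eta,\xi_\eta)$ lifts to a geometrically irreducible cover $Y\to X_{k(\Delta)}$ of degree $>1$. Let $\cY$ be the normalization of $X\times\Delta$ in its function field.

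Apply (\ref{dil}) to the total pull back $\Xi\subset\cC$ of $\xi$. The bundle $\cO(\Xi)$ has degree $\ell$ on $C_0$ and degree $0$ on the teeth, so $\cN$ is nef. Some tooth, say $C_1$, is disjoint from $\Xi$, and $H^0(C,\cN)\to H^0(C_1,f^*T_X)$ is onto. Hence $f|_C$ has an irreducible neighborhood $\cM$ in the scheme of sections with these properties:
\begin{itemize}
\item $\cM$ is smooth over $\Delta$, and its points have nef normal bundles;
\item $\cM_\eta$ maps to $M(f_\eta,\xi_\eta)$;
\item $\cM_0$ is irreducible, and restriction to $C_1$ maps it dominantly to $V$.
\end{itemize}

Let $\cC^*\subset\cC$ be the complement of $\Xi$ and of the $C_i$ with $i\ne1$. The evaluation map $\cM\times_\Delta\cC^*\to X\times\Delta$ is smooth, and it lifts generically to $\cY$. By (\ref{lift}) it lifts everywhere, into the \'etale locus $\cY^{et}$. Its special fiber $\cM_0\times(C_1\setminus\mbox{node})$ maps to one connected component $U$ of $\cY^{et}_0$.

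A general member of $V$ therefore lifts to the normalization of $X$ in $k(U)$. By (\ref{V}), the \'etale map $U\to X$ is birational, hence an open immersion. For general $v\in V$, the set $U$ contains the image under $v$ of $\p^1$ minus a fixed point. As $V$ is invariant under reparametrization, $U$ contains a complete very free curve $v$.

\smallskip
\emph{Step 3: the contradiction.} A section of $\cO_U(lH)$ that vanishes at $v(0)$ to order $>l\deg v$ vanishes on all nearby curves through $v(0)$, so it is zero. Thus $H^0(U,lH)$ is finite dimensional.

Choose a primitive element $z$ of $k(\cY)$ over $k(X\times\Delta)$ that lies in $H^0(\cY,lH)$ for some $l$. Let $t$ be a parameter at $0\in\Delta$. By \'etaleness, $U\to\cY$ extends to a section over $U\times\operatorname{Spec}k[t]/t^j$ for every $j$. Pulling back $z$ gives an element of
$$
\varprojlim_j\,H^0(U,lH)\otimes k[t]/t^j=H^0(U,lH)\otimes k[[t]].
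$$
This is a root of the minimal polynomial of $z$ in the function field of $X_{k((t))}$. That is impossible, since $Y$ is geometrically irreducible of degree $>1$.\qed
\end{say}

\begin{say}[Idea of the proof of (\ref{single})]
Suppose that $f$ lifts to a cover $Y$ that is \'etale over $x$. A section $z\in H^0(Y,lH)$ is then a power series at $x$ whose restriction to $f$ is a polynomial. We give $f$ a deep cusp at $x$. Such a cusp imposes as many conditions as a large bouquet of curves through $x$. Unlike the branches of a bouquet, it cannot be spread over several sheets of $Y$ by a lifting.

We show that $z$ agrees to high order with a section that comes from $X$, and that no nonzero section on $Y$ vanishes to that order. By (\ref{sections}), $Y$ is then trivial.

Controlling a cover through a curve that lifts to it is the theme of Nori's weak Lefschetz theorem \cite{nori}; compare also the algebraicity criteria of \cite{bost}. The differentiation argument is in the spirit of \cite{ekl}. The shape of the cusp comes from Kronecker's substitution. For a fixed cover of a torus, irreducibility over cosets of subtori is studied in \cite{zan}.
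\end{say}

For an integer $q\ge2$, set
$$
a=a_1=q^{n-1},\qquad a_i=a+q^{i-2}\quad(2\le i\le n),\qquad N=a_n\le2a.
$$
Let $x_1,\dots,x_n$ be local coordinates at $x$, and give $x_i$ the weight $a_i$.

\begin{lem}\label{zero}
Let $e_0\ge1$ and $q\ge4n(de_0+1)$. Let $f:\p^1\to X_K$ be free, of degree $\le2e_0a$, with $f(0)=x$ and $\ord_0(x_i\circ f)=a_i$. Let $f'$ be a lifting of $f$ to a cover $Y$ bounded by some $D\in|dH|$ with $x\notin D$. Then every nonzero $z\in H^0(Y,lH)$ vanishes at $f'(0)$ to order at most $4e_0l$.
\end{lem}

\begin{proof}
Expand $z$ at $f'(0)$ as a power series in the $x_i$. Let $\varphi$ be its part of lowest weight, and let $\omega$ be that weight. We first bound the multiplicity of $\varphi$ on the torus $(K^*)^n$.

Consider the linear forms $\lambda_j(\alpha)=\sum_i\lfloor a_i/q^j\rfloor\alpha_i$ on $\mathbb Z^n$, for $0\le j<n$. We have $\lambda_{n-1}=\sum\alpha_i$ and $\lambda_j-q\lambda_{j+1}=\alpha_{j+2}$, so they form a basis of the dual lattice. The fractional part of each $a_i/q^j$ is at most $1/q$. Hence every monomial $x^\alpha$ of $\varphi$ satisfies
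$$
0\le\omega/q^j-\lambda_j(\alpha)\le|\alpha|/q\le\omega/(aq).
$$
In the corresponding coordinates on the torus, $\varphi$ is a monomial times a polynomial of degree $\le n\omega/(aq)$. This number therefore bounds its multiplicity at every point of the torus.

Take the point given by the leading coefficients of the $x_i\circ f$. Some $\partial^{[\beta]}\varphi$ with $|\beta|\le n\omega/(aq)$ is nonzero there, and then $(\partial^{[\beta]}z)\circ f'\ne0$. So $\nu\le n\omega/(aq)$ in (\ref{leading}).

The section in (\ref{leading}) vanishes at $0$ to order $\ge\omega-\nu N$. Since $f$ is free, the summands of $\Sym^\nu f^*\Omega_X$ have degree $\le0$. Therefore
$$
\omega\le\nu N+2e_0a(l+\nu d)\le2e_0al+2a\nu(1+de_0)\le2e_0al+\omega/2.
$$
The order of $z$ is at most $\omega/a\le4e_0l$.
\end{proof}

\begin{say}[Two families of teeth]\label{teeth}
Assume from now on that $k$ is large. Let $W$ be an affine open subset of the family in (\ref{codim}) for $r=0$, and let $e_0$ be the degree of its members. Then $W(k)$ is dense. The map $W\times(\p^1\setminus0)\to X$ is smooth with geometrically irreducible generic fiber, and its image contains every point of codimension one.

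Let $\tilde X$ be the blow up of $X$ at $x$, with exceptional divisor $E\cong\p^{n-1}$. The tangent direction at $0$ gives a smooth map $W\to E$.

Let $T_1\subset W$ be a general linear section of dimension $n-1$, and then let $T_2$ be another one, general with respect to $T_1$. They are smooth and geometrically irreducible. Both are finite and \'etale over some dense open $E^0\subset E$. Let $U_i\subset T_i\times\p^1$ be the open set where the map to $\tilde X$ is defined and \'etale. It contains the generic point of $T_i\times0$. We need two more properties.
\begin{enumerate}
\item \emph{The images of $U_1$ and $U_2$ together contain every codimension one point of $X$.}

Indeed, $U_1$ misses only finitely many prime divisors. Over a general point of each of them, choose $(w,s)$ with $s\ne0$. Evaluation at $s$ is smooth and $F_w$ is an immersion. So $T\times\p^1\to X$ is \'etale at $(w,s)$ for a general linear section $T$ through $w$. Being \'etale at some point over a given divisor is an open condition on $T$.

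\item \emph{$P=U_1\times_{\tilde X}U_2$ is geometrically irreducible.}

Indeed, $U_1\times_X(W\times(\p^1\setminus0))$ is geometrically irreducible and dominates $W$. Its part over $T_2$ is geometrically irreducible by Bertini's theorem \cite[6.3]{jou}, since $n-1\ge1$. That part contains a dense open subset of $P$, because $P$ is \'etale over $\tilde X$.
\end{enumerate}

As $W(k)$ is dense, we can take the $T_i$ defined over $k$ and with $k$-points. Then $T_i(k)$ is dense. Pick $w_i\in T_i(k)$ with distinct directions in $E^0$. Choose linear forms $h,h_1,\dots,h_n$ over $k$ such that the $x_i=h_i/h$ are local coordinates at $x$, in which these directions are $(1{:}0{:}\cdots{:}0)$ and $(1{:}\cdots{:}1)$. Let $\m$ be the maximal ideal of $\hat\cO_{X,x}$, and let $s$ be the coordinate on $\p^1$.
\end{say}

\begin{lem}\label{bouquet}
There are integers $c_2\ge c_1>4e_0$ with the following property. Let $l\ge1$ and $J=c_1l$. For $i=1,2$, let $\Sigma_i\subset T_i(k)$ be a set whose image in $E$ lies in $E^0$ and on no hypersurface of degree $\le c_2l$. Let $z\in\hat\cO_{X,x}$. Assume that for every $g\in\Sigma_1\cup\Sigma_2$, the series $g^*(h^lz)$ agrees modulo $s^J$ with a global section of $g^*\cO(lH)$. Then
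$$
z\equiv\phi/h^l\pmod{\m^J}\quad\mbox{for some }\phi\in H^0(X,lH).
$$
\end{lem}

\begin{proof}
On $T_i\times\p^1$, the forms $F^*h$ and $F^*h_j$ are polynomials in $s$ of degree $\le e_0$, with coefficients in $k[T_i]$. We normalize them so that $F^*h$ has constant term 1. Filter $k[T_i]$ by the degree in a finite set of generators that includes all these coefficients. The series $\sum\gamma_js^j$ with $\deg\gamma_j\le j$ form a complete local ring containing $F^*h$ and the $F^*h_j$. So
$$
F^*(h^lz)=\sum_j\gamma_js^j\quad\mbox{with }\deg\gamma_j\le j.
$$

For $le_0<j<J$, the function $\gamma_j$ vanishes on $\Sigma_i$. Its norm to $E$ is regular on $E^0$ and vanishes on the image of $\Sigma_i$. If the norm is nonzero, its polar divisor, and hence its zero divisor, has degree $O(J)$. So $\gamma_j=0$ once $c_2/c_1$ is large. Thus $Z_i=\sum_{j\le le_0}\gamma_js^j$ is a global section of $F^*\cO(lH)$ on $T_i\times\p^1$ that agrees with $F^*(h^lz)$ modulo $s^J$.

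Fix a prime divisor of $P$ that dominates both $T_1\times0$ and $T_2\times0$. The rational function $Z_1/h^l-Z_2/h^l$ on $P$ vanishes along it to order $\ge J$. It is a polynomial of degree $\le(2e_0+1)l$ in a fixed finite set of rational functions. So on a fixed normal projective compactification of $P$, its polar divisor has degree $O(l)$. Hence it is zero once $c_1$ is large.

By (\ref{teeth}.2), $k(P)=k(U_1)\otimes_{k(X)}k(U_2)$. So $Z_1$ and $Z_2$ come from one rational section $\phi$ of $\cO_X(lH)$, which is regular by (\ref{teeth}.1). Finally, $z-\phi/h^l$ vanishes to order $\ge J$ along $T_1\times0$, hence along $E$.
\end{proof}

\begin{say}[Main construction]\label{constr}
Given $d$, set
$$
l=nd+c_0,\qquad J=c_1l,\qquad q=\max\{2c_2l+1,\ 4n(de_0+1)\}.
$$
Thus $q=O(d)$. Since $J\le q$, we have $J(N-a)\le a<N$, that is,
\begin{equation}\tag{\ref{constr}.1}
Ja>(J-1)N.
\end{equation}
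Identify $\hat\cO_{X,x}/\m^J$ with the polynomials of degree $<J$ in the $x_i$. Choose a complement $\mathcal P$ to the image of $H^0(X,lH)$ under $\phi\mapsto\phi/h^l$.

We construct a very free $k$-morphism $f$ of degree $Ne_0$, with $f(0)=x$ and $\ord_0(x_i\circ f)=a_i$, such that the linear map
\begin{equation}\tag{\ref{constr}.2}
H^0(\p^1,f^*\cO(lH))\oplus\mathcal P\to k[[s]]/(s^{Ja}),\qquad(Z,z)\mapsto Z/f^*h^l-z\circ f,
\end{equation}
is injective.

\smallskip
\emph{The teeth.} Define $\kappa:\A^1\to E$ by
$$
\kappa(s)=(1:s:s^q:\cdots:s^{q^{n-2}}).
$$
The points $\kappa(0)$ and $\kappa(1)$ are the directions of $w_1$ and $w_2$. So each smooth curve $T_i\times_E\kappa^{-1}(E^0)$ has a $k$-point, hence infinitely many. Choose distinct $s_1,\dots,s_N\in k^*$ and curves $g_j$ with directions $\kappa(s_j)\in E^0$, at least $a/2$ of them in $T_1(k)$ and at least $a/2$ in $T_2(k)$.

A nonzero form of degree $<q/2$ pulls back under $\kappa$ to a polynomial of degree $<a/2$. This polynomial is nonzero, by the uniqueness of expansions in base $q$. So (\ref{bouquet}) applies to the $g_j$.

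\smallskip
\emph{The smoothing.} Let $\cC\to\A^1_t$ be the blow up of $\p^1\times\A^1$ at the points $(s_j,0)$. Its special fiber is a comb $C=C_0\cup C_1\cup\dots\cup C_N$, with $C_0^2=-N$. Let $\sigma$ be the section $s=0$. Apply (\ref{dil}) to the constant map $x$ and to $\Xi=a\sigma+C_0$. Over any subscheme supported on $\Xi$, the coordinates $x_i$ identify $\cX$ with the total space of $\cO(-\Xi)^{\oplus n}$.

Put $Q(s)=\prod_j(s-s_j)$. Near $\sigma\cup C_0$, the functions
$$
u_i=t\,s^{a_i}/Q(s)
$$
are sections of $\cO(-\Xi)$; they are regular at $s=\infty$ because $a_i\le N$. They define compatible sections of $\cX$ over $C_0$ and over $\Theta=(N-a+1)\sigma$.

On $C_j$, the coordinate $v=t/(s-s_j)$ vanishes at the node, and $u_i=v\,s_j^{a_i}/Q'(s_j)$. Rescale the parameter of $g_j$ so that $x_i\circ g_j\equiv u_i\pmod{v^2}$. Then the $g_j$ extend our section from $C_0$ to all of $C$.

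Its normal bundle $\cN$ is $\cO(N-a)^{\oplus n}$ on $C_0$ and $g_j^*T_X(-1)$ on $C_j$. So $\cN$ is nef and $H^1(C,\cN(-\Theta))=0$. Hence the scheme of sections that agree with $(u_i)$ on $\Theta$ is smooth over $\A^1$ at this $k$-point. Let $\mathcal S$ be a small irreducible neighborhood of the point.

A point of $\mathcal S$ with $t\ne0$ is a map $f:\p^1\to X$ of degree $Ne_0$, with $f^*T_X(-a)$ nef and
$$
x_i\circ f\equiv t\,s^{a_i}/Q(s)\pmod{s^{N+1}}.
$$
So $f$ is very free and has the required orders at $0$.

\smallskip
\emph{Injectivity.} This is an open condition, and $\mathcal S(k)$ is dense. So it is enough to check it at the generic point of a section of $\mathcal S$ over $k[[t]]$ through the comb. Let $f:\cC_{k[[t]]}\to X$ be the corresponding map.

Suppose that $(Z,z)$ is a nonzero element of the kernel over $k((t))$. Scale it so that $Z$ is regular on $\cC_{k[[t]]}$, $z\in\mathcal P\otimes k[[t]]$, and the reduction $(\bar Z,\bar z)$ modulo $t$ is nonzero.

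The function $\psi=Z/f^*h^l-z\circ f$ is regular near $C_0$ and vanishes to order $\ge Ja$ along $\sigma$. If $\psi\ne0$, let $\mu$ be its order along $C_0$. Intersecting its divisor with $C_0$ gives $\mu N\ge Ja$, so $\mu\ge J$ by (\ref{constr}.1). In any case, $\psi|_{C_j}$ vanishes to order $\ge J$ at the node for every $j\ge1$.

By (\ref{bouquet}), $\bar z$ lies in the image of $H^0(X,lH)$, so $\bar z=0$. Then $\bar Z|_{C_j}$ vanishes at the node to order $\ge J>le_0$, so it is zero. Also $\bar Z|_{C_0}$ is constant, hence zero. This contradiction completes the construction.
\end{say}

\begin{say}[Proof of (\ref{single})]\label{end}
Take $f$ from (\ref{constr}). Its degree is $Ne_0\le2e_0q^{n-1}=O(d^{n-1})$.

Let $D\not\ni x$ have degree $\le d$. A component of degree $d'$ lies on a hypersurface of degree $d'$ that avoids $x$, namely a general cone over it. So we may enlarge $D$ and assume that $D\in|dH|$.

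Suppose that $f'$ lifts $f$ to a cover $Y$ bounded by $D$, and let $z\in H^0(Y,lH)$. Expanding at $f'(0)$, we find $\phi\in H^0(X_K,lH)$ and $z'\in\mathcal P_K$ with $(z-\phi)/h^l\equiv z'\pmod{\m^J}$. Since $f^*\m^J\subset(s^{Ja})$, the pair $(f'^*(z-\phi),z')$ lies in the kernel of (\ref{constr}.2). Thus $z'=0$.

So $z-\phi$ vanishes at $f'(0)$ to order $\ge J>4e_0l$, and $z=\phi$ by (\ref{zero}). We have shown that $H^0(Y,lH)=H^0(X_K,lH)$. By (\ref{sections}), $Y$ is trivial.\qed
\end{say}

\section{Sharpness of the bounds}

Here $X$ is any smooth projective variety of dimension $n\ge2$ over an algebraically closed field $K$.

\begin{exmp}\label{kummer}
Assume that $0\ne h_1\in H^0(X,jH)$ vanishes on the image of $f:\p^1\to X$. Let $h_2\in H^0(X,jH)$ be general, and let $m\in\{2,3\}$ be invertible in $K$. Then
$$
z^m=1+h_1/h_2
$$
defines a nontrivial tame cover, since the right side has a simple pole. It is bounded by $D=(h_2(h_1+h_2)=0)$, which avoids $f(0)$. The curve lifts by $z=1$.

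If $f$ has degree $e$, such an $h_1$ exists as soon as $h^0(X,jH)>je+1$, hence for some $j=O(e^{1/(n-1)})$. This gives the first bound in (\ref{sharp}.1). It also shows that $Z$ cannot be a point in (\ref{codim}.3). So $r<\dim W=\deg F_w^*T_X$, which gives the second bound.
\end{exmp}

\begin{prop}\label{lang}
Let $K$ have characteristic $p$, and let $H$ be any effective very ample divisor. Let $f:\p^1\to X$ have $df\ne0$ and image not contained in $H$. Let $\rho$ be the divisor of zeros of $df$. If $\rho\le f^*H$, then $f$ lifts to a nontrivial cover bounded by $(4p^2+1)H$.
\end{prop}

\begin{proof}
View $S_j=H^0(X,jH)$ and $V_j=H^0(\p^1,jf^*H)$ as spaces of rational functions, and put $e=\deg f^*H$. For a vector $u$, let $u^{(p)}$ be the vector of $p$th powers of its entries.

\smallskip
\emph{Step 1.} Put $c=p^2$. Let $\Phi$ be a square matrix such that $\Phi$ and $\Phi^{-1}$ have entries in $S_c$. Lang's equation
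$$
u^{(p)}=\Phi u
$$
defines a finite \'etale scheme over $X\setminus H$. We claim that its components give covers bounded by $(4c+1)H$.

Use the notation of (\ref{taylor}). Let $\theta$ be a local equation of $H$, and set $\tau=\tau_b$ with $b=\theta^{4c+1}$. The vector $\theta^cu$ is integral, hence so is $\theta^{2c}u^{(p)}$. The difference $\delta=\tau(u)-u$ has no constant term and satisfies
$$
\delta=\bigl(\tau(\Phi^{-1})-\Phi^{-1}\bigr)u^{(p)}+\tau(\Phi^{-1})\,\delta^{(p)}.
$$
The matrix $\tau(\Phi^{-1})-\Phi^{-1}$ is divisible by $\theta^{3c}$, so the first term is divisible by $\theta^c$. By induction on the degree in $\epsilon$, so is $\delta$. Hence $\tau(\theta^cu)$ is integral, and the claim follows from (\ref{taylor}).

\smallskip
\emph{Step 2.} Suppose that some nonzero $g\in S_{2p}$ vanishes on the curve. Choose it with polar divisor of least degree. If $g=\psi^p-\psi$, then $\psi$ is constant on the curve, and subtracting that constant contradicts the choice of $g$. So $z^p-z=g$ is a nontrivial cover, and $f$ lifts to it. It is of the above type, with $u=(z,1)$ and $\Phi=\left(\begin{smallmatrix}1&g\\0&1\end{smallmatrix}\right)$. We may therefore assume that $f^*$ is injective on $S_{2p}$.

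\smallskip
\emph{Step 3.} Let $v$ be the column vector formed by a basis $v_i=s^iv_0$ of $V_{p-1}$. We find matrices $\Psi_1$ over $S_{(p-1)^2}$ and $\Psi_2$ over $S_{p-1}$ such that, along $f$,
$$
v^{(p)}=\Psi_1v\qquad\mbox{and}\qquad v=\Psi_2v^{(p)}.
$$
The base point free pencil trick gives $f^*S_1\cdot V_j=V_{j+1}$ for $j\ge1$. This yields $\Psi_1$.

For $\Psi_2$, let $\mathcal I\subset\mathrm{Fr}_*\cO((p-1)f^*H)$ be the subsheaf generated by $f^*S_{p-1}$. At a point where $\rho$ has multiplicity $m-1$, some affine coordinate $y$ of the embedding has $\ord(dy)=m-1$, and $p\nmid m$. The ring $\hat\cO^p[y]=\sum_{i<p}\hat\cO^py^i$ contains elements of orders $p$ and $m$. So it contains all series of order $\ge(p-1)(m-1)$. Therefore
$$
\mathcal I\supset\mathrm{Fr}_*\cO\bigl((p-1)(f^*H-\rho)\bigr)\supset\mathrm{Fr}_*\cO.
$$

The kernel of the surjection from the trivial bundle to $\mathcal I$ has degree $\ge-(p-1)e$ and no positive summand. So each of its summands has degree $\ge-(p-1)e$, and its twist by $(p-1)f^*H$ has no $H^1$. Thus the products of elements of $f^*S_{p-1}$ with the $v_i^p$ span $H^0(\mathcal I((p-1)f^*H))$. This space contains $V_{p(p-1)}\supset V_{p-1}$, which yields $\Psi_2$.

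\smallskip
\emph{Step 4.} As in Whitehead's lemma, set
$$
\Phi=\begin{pmatrix}\Psi_1&I\\ \Psi_2\Psi_1-I&\Psi_2\end{pmatrix},\qquad
\Phi^{-1}=\begin{pmatrix}\Psi_2&-I\\ I-\Psi_1\Psi_2&\Psi_1\end{pmatrix}.
$$
Both have entries in $S_{p(p-1)}$. Along $f$, the vector $(v,0)$ solves $u^{(p)}=\Phi u$. So $f$ lifts to one of the covers of Step 1.

Suppose that this cover is trivial. Then the $v_i$ extend to functions $\tilde v_i$ on $X\setminus H$, and the equation shows that $\tilde v_i\in S_p$. Since $f^*$ is injective on $S_{2p}$, we get $\tilde v_{i+1}\tilde v_0=\tilde v_i\tilde v_1$, and $S_1$ lies in the span of the $\tilde v_i$. Hence $K(X)=K(\tilde v_1/\tilde v_0)$, contradicting $n\ge2$.
\end{proof}

\begin{say}[Proof of (\ref{sharp}.2--3)]
For an immersion $\rho=0$, so (\ref{lang}) applies to any hyperplane section that avoids $x$. This gives (\ref{sharp}.2).

For (\ref{sharp}.3), let $f$ have degree $e$. Factoring out a power of Frobenius does not change the map on $\pi_1$, so we may assume that $df\ne0$. A separable projection to $\p^1$ shows that $\deg\rho\le2e-2$. For some $j=O(e^{1/n})$ there is then a nonzero $h_1\in H^0(X,jH)$ with $f^*h_1$ vanishing on $\rho$. If $f^*h_1=0$, use (\ref{kummer}). Otherwise apply (\ref{lang}) to the divisor $(h_1=0)$. In both cases $f$ fails for a divisor of degree $O(e^{1/n})$ that does not contain it.\qed
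\end{say}

\section{Applications to non-closed fields}

We return to the notation of Section 1.

\begin{cor}\label{anyfield}
Let $k$ be any field. There is a constant $c$ such that for every $d\ge1$ there is a family $W_d\times\p^1\to X$ of very free curves through $x$, defined over $k$ and of degree $\le cd^{n-1}$, with the following properties.
\begin{enumerate}
\item $W_d$ is smooth and geometrically irreducible, and it has a $k((u))$-point.
\item \emph{Every} geometric member has the surjectivity property of (\ref{single}).
\end{enumerate}
\end{cor}

\begin{proof}
Carry out (\ref{constr}) over the large field $k((u))$. The argument in (\ref{end}) uses only the degree and freeness of $f$, the orders of the $x_i\circ f$, and the injectivity of (\ref{constr}.2). These data spread out over a finitely generated $k$-subalgebra of $k((u))$. Since $k((u))/k$ is a regular extension, the spectrum of that subalgebra is geometrically integral. Take $W_d$ to be a small open subset of it.
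\end{proof}

In \cite{kol00,kol03}, a torsor over an open subset of $X$ is restricted to a rational curve that is chosen for that torsor. The same deduction now works with one curve for all of them.

\begin{cor}
Let $k$ be large and $f$ as in (\ref{single}). Let $D\not\ni x$ be an effective $k$-divisor of degree $\le d$, and let $G$ be a smooth linear algebraic group over $k$ with identity component $G^0$. Let $Y^0\to X\setminus D$ be a geometrically irreducible $G$-torsor. In positive characteristic, assume that the cover given by $Y^0/G^0$ is bounded by $D$. Then $\p^1\times_XY^0$ is a geometrically irreducible $G$-torsor over an open subset of $\p^1_k$, and its fiber over $0$ is $Y^0_x$.
\end{cor}

\begin{proof}
The pull back of the finite \'etale cover $Y^0/G^0$ is geometrically irreducible by (\ref{single}). The map $Y^0\to Y^0/G^0$ is smooth with geometrically irreducible fibers.
\end{proof}

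\end{document}
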